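\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\BH}{\mathbb{H}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bfseries Paths in scale invariant random fractals\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fractal ball model and Mandelbrot's fractal percolation in $\BR^d$ contain continuous paths whenever they are not totally disconnected. This holds in every dimension and includes the critical point, whereas the corresponding theorem of Meester from 1992 is restricted to the plane. We also show that the length of the shortest macroscopic connection has a growth exponent. This exponent equals the least Hausdorff dimension of a non-trivial connected subset, and it is attained by a path of the matching H\"older regularity. The results apply to the ideal boundaries of the cells of Poisson hyperplane tessellations in hyperbolic space.
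\end{abstract}

\section{Introduction}

A classical way to produce a random fractal is to delete random sets of all small sizes from Euclidean space, in such a way that every scale is statistically the same. The best known examples are Mandelbrot's fractal percolation \cite{Mandelbrot}, where the deleted sets are grid cubes, and the fractal ball model, where they form a Poisson process of balls. Chayes, Chayes and Durrett \cite{CCD} discovered that the remaining set can be a dust or can have large connected components, depending on the parameter. For higher dimensions we refer to \cite{BC08,BC10,CCGS,O96}. In particular, Broman and Camia \cite{BC10} proved that non-trivial components are present at the critical point. Fractals of this kind also describe how percolation models in hyperbolic space look at infinity. Betken, Broman, Gusakova and Th\"ale \cite{BBGT} used this to establish a phase transition for fat Poisson cylinders, and in doing so they raised the question of which further phases the fractal ball model has.

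This paper addresses a basic instance of that question: does the connected phase contain paths? The components of these fractals arise as decreasing intersections of connected sets. Such an intersection may contain no non-constant path at all, as the pseudo-arc shows, because the paths in the approximating sets can be forced to run back and forth more and more often. For planar fractal percolation this possibility was excluded by Meester \cite{Meester}. For $d\geq 3$ one finds paths inside a planar section when few enough sets are deleted, but this does not reach the critical point of the $d$-dimensional model. To our knowledge it has remained open whether there is a phase with non-trivial components and no paths. We show that there is none, and we determine how regular the best paths are.

Let $d\geq2$ and $\lambda>0$. As in \cite{BBGT}, let $\Psi(\lambda\mu^E)$ be a Poisson process on $\BR^d\times(0,1]$ with intensity measure $\lambda\mu^E$, where $\mu^E(\mathrm d(x,r))=\mathrm dx\,r^{-(d+1)}\mathrm dr$. Writing $B(x,r)$ for the open Euclidean ball, the vacant set of the fractal ball model is
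\[
\CV(\lambda\mu^E):=\BR^d\setminus\bigcup_{(x,r)\in\Psi(\lambda\mu^E)}B(x,r).
\]
We call a connected set \emph{non-trivial} if it has more than one point, and put
\[
\lambda_c:=\sup\{\lambda>0:\BP(\CV(\lambda\mu^E)\text{ has a non-trivial component})>0\}.
\]
It is known that $0<\lambda_c<\infty$, see \cite{BC10}.

Throughout, $\|\cdot\|$ is the maximum norm. For $s\geq1$, a path $f:[0,1]\to\BR^d$ is called \emph{$s$-regular} if it is not constant and, for some $C<\infty$,
\begin{equation}\label{eq:regular}
\|f(u)-f(v)\|\leq C\,|u-v|^{1/s}\log^3\frac{e}{|u-v|},\qquad u\neq v.
\end{equation}
Such a path is H\"older continuous of every order $\alpha<1/s$, so its image has upper box dimension at most $s$. To measure the length of connections, let $\CV_m$ be the complement of the balls of radius larger than $2^{-m}$. Let $L_m(R)$ be the least $n$ for which there are points $x_0,\ldots,x_n\in\CV_m\cap[-R,R]^d$ with $\|x_i-x_{i-1}\|\leq2^{-m}$ for all $i$ and $\|x_n-x_0\|\geq1$.

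\begin{theorem}\label{thm:ball}
Let $d\geq2$ and $0<\lambda\leq\lambda_c$. There is a constant $s_*=s_*(d,\lambda)\in(1,d]$ such that, almost surely,
\begin{itemize}
\item[(i)] $\CV(\lambda\mu^E)$ contains $s_*$-regular paths of arbitrarily large diameter;
\item[(ii)] every non-trivial connected subset of $\CV(\lambda\mu^E)$ has Hausdorff dimension at least $s_*$;
\item[(iii)] for all sufficiently large $R$ we have $\displaystyle\lim_{m\to\infty}\frac{\log L_m(R)}{m\log2}=s_*$.
\end{itemize}
The function $\lambda\mapsto s_*(d,\lambda)$ is non-decreasing and left-continuous on $(0,\lambda_c]$.
\end{theorem}

Thus paths and non-trivial components appear at exactly the same intensities. By (ii), the paths in (i) have dimension exactly $s_*$, and no non-constant path in the fractal is H\"older continuous of an order larger than $1/s_*$.

\begin{remark}\label{rem:limits}
We do not prove that \emph{every} component is path connected, or that every crossing of a prescribed domain can be realized by a path. Likewise, (iii) concerns the shortest macroscopic connection in a large box, and not the distance between prescribed sets. Remark \ref{rem:annuli} shows that large annuli are crossed by $s_*$-regular paths with probability tending to one.
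\end{remark}

The same results hold for fractal percolation. Fix an integer $M\geq2$ and $p\in(0,1)$. Divide $[0,1]^d$ into $M^d$ closed cubes, retain each of them independently with probability $p$, and repeat this inside every retained cube. Let $\CD$ be the limit set, and let $p_c=p_c(d,M)\in(0,1)$ be the infimum of those $p$ for which $\CD$ has a non-trivial component with positive probability. Let $\ell_m(\delta)$ be the least number of surviving cubes of generation $m$ whose union is connected and has diameter at least $\delta$.

\begin{theorem}\label{thm:Mandelbrot}
Let $d,M\geq2$ and $p_c\leq p<1$. There is a constant $s_*=s_*(d,M,p)\in(1,d]$ such that, almost surely on $\{\CD\neq\emptyset\}$,
\begin{itemize}
\item[(i)] $\CD$ contains an $s_*$-regular path;
\item[(ii)] every non-trivial connected subset of $\CD$ has Hausdorff dimension at least $s_*$;
\item[(iii)] for all sufficiently small $\delta>0$ we have $\ell_m(\delta)=M^{s_*m+o(m)}$ as $m\to\infty$.
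\end{itemize}
\end{theorem}

Let us compare this with earlier work. In the plane, Chayes \cite{Chayes} proved that the length of the shortest crossing grows at least like a power larger than one of the resolution, and Orzechowski \cite{O98} bounded the box dimension of crossings from below. In all dimensions, fractal percolation is unrectifiable by \cite{BJJKP}. These are one-sided estimates. The existence of the exponent in (iii), and its identification in (i) and (ii), appear to be new even for $d=2$.

The usual route to continuous limit curves is the criterion of Aizenman and Burchard \cite{AB}, which requires that many separate crossings of an annulus are unlikely. In the plane, separate crossings alternate with crossings by the deleted set, and two transversal curves have to meet. Both facts fail for $d\geq3$. Our argument needs no estimate on multiple crossings and never joins two curves. It shows that if oscillations were unavoidable, they would compound from one scale to the next, and every non-trivial connected subset of the fractal would have dimension larger than $d$.

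Several ingredients come from earlier papers. Combining a Peierls bound with scale invariance to get a finite-size criterion goes back to \cite{CCD,BC10}. Percolation arguments across scales were used to construct a distance exponent for a planar model in \cite{DZZ}. The parametrization in Section \ref{sec:paths} is a discrete version of the one in \cite{AB}. The inequality $s_*>1$ rests on the idea, found in \cite{AB,Chayes}, that straight runs are rare.

Our last statement concerns hyperbolic space. In the half-space model $\BH^{d+1}=\BR^d\times(0,\infty)$, an isometry invariant Poisson process of hyperplanes consists of hemispheres whose centres and radii have intensity $\lambda\,\mathrm dx\,r^{-(d+1)}\mathrm dr$ on $\BR^d\times(0,\infty)$. Its cells are the components of the complement of these hemispheres. B\"uhler, Gusakova and Recke \cite{BGR} completed the description of the intensities at which some cell has a non-empty ideal boundary. Theorem \ref{thm:ball} gives a dichotomy for the topology of these boundaries.

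\begin{corollary}\label{cor:cells}
Let $d\geq2$. If $\lambda>\lambda_c$, then almost surely every cell has a totally disconnected ideal boundary. If $0<\lambda\leq\lambda_c$, then almost surely some cell contains a set $f([0,1])\times(0,h)$, where $h>0$ and $f$ is an $s_*$-regular path in $\BR^d$.
\end{corollary}

Section \ref{sec:prelim} introduces a class of random fractals containing both models and explains the strategy. In Section \ref{sec:exponent} we define $s_*$, state three auxiliary results (Theorems \ref{thm:criterion}, \ref{thm:paths} and \ref{thm:rough}) and deduce Theorem \ref{thm:ball} from them. They are proved in Sections \ref{sec:criterion}, \ref{sec:paths} and \ref{sec:rough}. Section \ref{sec:applications} contains the proofs of Theorem \ref{thm:Mandelbrot} and Corollary \ref{cor:cells}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Distances and diameters refer to $\|\cdot\|$ unless stated otherwise, and $Q(r):=[-r,r]^d$. For $x\in\BR^d$, the point $\lfloor x\rfloor\in\BZ^d$ is obtained by rounding each coordinate down. Two sites of $\BZ^d$ are neighbours if they are at distance $1$, and connectedness in $\BZ^d$ refers to this relation. Note that $\|x-y\|\leq1$ implies $\|\lfloor x\rfloor-\lfloor y\rfloor\|\leq1$.

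A \emph{chain} with $n\geq1$ steps is a sequence $\gamma=(x_0,\ldots,x_n)$ in $\BR^d$. Its \emph{mesh} is $\max_i\|x_i-x_{i-1}\|$ and its \emph{span} is $\|x_n-x_0\|$. It lies in a set if all its points do. A \emph{subchain} is a chain formed by consecutive points of $\gamma$.

Fix an integer $M\geq2$. For $k\geq0$, the \emph{$k$-marks} of $\gamma$ are the indices $0=i_0<i_1<\ldots<i_N$ defined by
\[
i_{a+1}:=\min\{i>i_a:\|x_i-x_{i_a}\|\geq M^{-k}\}
\]
for as long as such an index exists. We write $N_k(\gamma):=N$. The marks cut out $N_k(\gamma)$ subchains of span at least $M^{-k}$, no two of which share a step.

\subsection{Cascades}

A \emph{cascade} is a family $(V_{k,m})_{0\leq k\leq m}$ of random closed subsets of $\BR^d$ with the following properties, where $V_m:=V_{0,m}$.
\begin{itemize}
\item[(C1)] If $k'\leq k\leq m\leq m'$, then $V_{k',m'}\subset V_{k,m}$.
\item[(C2)] For all $k\geq0$ and $z\in\BZ^d$, the sequence $(M^kV_{k,k+m}-z)_{m\geq0}$ has the law of $(V_m)_{m\geq0}$.
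\item[(C3)] There is $\rho\in\BN$ such that the restrictions of $(V_m)_{m\geq0}$ to any two compact sets at distance more than $\rho$ are independent.
\end{itemize}
One should think of $V_{k,m}$ as what remains after the deletions at the scales between $M^{-m}$ and $M^{-k}$. The fractal is $V:=\bigcap_mV_m$. We say that the cascade \emph{has holes} if $\BP(V_1\cap Q(R)=\emptyset)>0$ for every $R>0$. We let $L_m(R)$ be the least number of steps of a chain in $V_m\cap Q(R)$ with mesh at most $M^{-m}$ and span at least $1$. The infimum of the empty set is $\infty$. We work on a complete probability space. The events below that assert the existence of a chain or a path are analytic, and hence measurable.

For the fractal ball model, take $M=2$ and let $V_{k,m}$ be the complement of the balls with radius in $(2^{-m},2^{-k}]$. This is a cascade with $\rho=2$, it has holes, and $V=\CV(\lambda\mu^E)$. Any other stationary semi-scale invariant Poisson process of open sets of bounded diameter gives a cascade in the same way.

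For fractal percolation, retain each closed cube of each grid $M^{-j}\BZ^d$, $j\geq1$, independently with probability $p$. Let $V_{k,k}=\BR^d$. For $m>k$, let $V_{k,m}$ be the union of the retained cubes of generation $m$ whose ancestors in generations $k+1,\ldots,m-1$ are also retained. This is a cascade with $\rho=1$, and it has holes since $p<1$. Here $V$ is a union of independent copies of $\CD$, one in each unit cube.

\subsection{Outline of the proof}

We give each step of a chain a cost equal to its length raised to a power $t$. The exponent $s_*$ is the supremum of those $t$ for which a macroscopic distance cannot be covered inside the fractal at arbitrarily small cost. The proof has three main steps.
\begin{enumerate}
\item A cover of a connected set yields a chain. Hence every non-trivial connected subset of $V$ has dimension at least $s_*$, and $s_*\leq d$ if such a set exists.
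\item Suppose that at some finite resolution, with high probability, each chain crossing an annulus has $N_k$ well above $M^{sk}$ for some $k$. Each of its $N_k$ pieces crosses a long row of smaller annuli. By a Peierls bound one of these is typical, and the same reasoning applies inside it. Iterating, we get $s_*>s$.
\item The supposition in step 2 is therefore false for $s=s_*$. So with probability bounded away from zero there are chains, at every resolution, which obey the bound on $N_k$ for all $k$ at once. A subsequence of them converges to a path.
\end{enumerate}

\subsection{A Peierls bound}

A random set of open sites in $\BZ^d$ is called \emph{$D$-dependent} if the states of any finitely many sites at mutual distances larger than $D$ are independent.

\begin{lemma}\label{lem:Peierls}
For every $D\in\BN$ there is $\eps(d,D)\in(0,1)$ with the following property. Consider a $D$-dependent process in which each site is open with probability at most $\eps(d,D)$. For $z\in\BZ^d$ and $n\geq1$, the probability that $z$ belongs to a connected set of $n$ sites, at least half of which are open, is at most $e^{-n}$.
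\end{lemma}

\begin{proof}
Walking around a spanning tree shows that at most $9^{dn}$ connected sets of $n$ sites contain $z$. Each has at most $2^n$ subsets. A subset of size at least $n/2$ contains at least $\theta n$ sites at mutual distances larger than $D$, where $\theta=\frac12(2D+1)^{-d}$. If the sites are open with probability at most $\eps$, the probability in question is thus at most $(2\cdot9^d\eps^\theta)^n$. This is at most $e^{-n}$ for small $\eps$.
\end{proof}

\section{The exponent of a cascade}\label{sec:exponent}

For $t>0$, $m\geq0$ and a chain $\gamma=(x_0,\ldots,x_n)$, put
\[
\cost_{t,m}(\gamma):=\sum_{i=1}^n\max\{\|x_i-x_{i-1}\|,M^{-m}\}^t.
\]
We call $t$ \emph{admissible} if almost surely, for every $R\in\BN$,
\[
\kappa_t(R):=\inf\{\cost_{t,m}(\gamma):m\geq0,\ \gamma\text{ is a chain in }V_m\cap Q(R)\text{ of span at least }1/R\}>0.
\]
The value $t=1$ is admissible by the triangle inequality. Since the steps of a chain in $Q(R)$ are bounded by $2R$, every positive number below an admissible one is admissible. We define
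\[
s_*:=\sup\{t:t\text{ is admissible}\}\in[1,\infty].
\]

\begin{lemma}\label{lem:lower}
Let $t$ be admissible. Then the following holds almost surely.
\begin{itemize}
\item[(a)] For all $R\in\BN$ and $m\geq0$, a chain in $V_m\cap Q(R)$ with mesh at most $M^{-m}$ and span at least $1/R$ has at least $\kappa_t(R)M^{tm}$ steps.
\item[(b)] Every non-trivial connected set $E\subset V$ has Hausdorff dimension at least $t$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) each step costs exactly $M^{-tm}$, which gives the claim.

For (b), take distinct $x,y\in E$ and an integer $R\geq\|x\|+2$ with $\|x-y\|\geq1/R$. Let $(U_i)$ be a countable cover of $E$ by open sets of diameter at most $1$. As $E$ is connected, there are distinct members $U_{i_1},\ldots,U_{i_n}$ with $x\in U_{i_1}$, $y\in U_{i_n}$ and $E\cap U_{i_a}\cap U_{i_{a+1}}\neq\emptyset$ for $a<n$. Choosing a point in each of these intersections gives a chain in $E$ from $x$ to $y$ whose $a$-th step has length at most $\diam U_{i_a}$. Stop it at its first point at distance at least $1/R$ from $x$. The stopped chain lies in $V_m\cap Q(R)$ for all $m$. Letting $m\to\infty$ in its cost, we get $\sum_i(\diam U_i)^t\geq\kappa_t(R)$. So $E$ has positive $t$-dimensional Hausdorff measure.
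\end{proof}

We now describe the finite-size criterion. Fix an integer $b\geq2$. A chain $(x_0,\ldots,x_n)$ is a \emph{crossing} if it lies in $Q(b+1)$, has mesh at most $1$, and satisfies $\|x_0\|\leq1$ and $\|x_n\|\geq b$. Set
\[
D:=2b+2+\rho\qquad\text{and}\qquad\eps:=\eps(d,D).
\]
Choose $A\geq b+2$ so large that
\begin{equation}\label{eq:A}
\sum_{k=0}^\infty\big((2b+3)A(k+1)M^{k+1}\big)^d\,e^{b+1-A(k+1)}\leq\frac\eps2.
\end{equation}
Let $j(k)$ be the least integer with $M^{j(k)}\geq A(k+1)$, and put $l(k):=k+j(k)$. Then $l$ is increasing, $l(k)\geq k+1$, and
\begin{equation}\label{eq:l}
M^{l(k)}\leq A(k+1)M^{k+1}.
\end{equation}
These quantities depend only on $d$, $M$, $\rho$ and $b$. For $s\geq1$ and $m\geq0$ define the event
\[
\CT_m(s):=\left\{\begin{array}{c}\text{there is a crossing $\gamma$ in $V_m$ of mesh at most $M^{-m}$}\\[2pt]
\text{with $N_k(\gamma)\leq M^{s\,l(k)}$ for all $0\leq k\leq m$}\end{array}\right\}.
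\]
By (C1) these events decrease in $m$. We write $\CT(s):=\bigcap_m\CT_m(s)$.

\begin{theorem}\label{thm:criterion}
If $\BP(\CT_m(s))\leq\eps/2$ for some $m\geq0$, then $s_*>s$.
\end{theorem}

\begin{theorem}\label{thm:paths}
On the event $\CT(s)$, the set $V\cap Q(b+1)$ contains an $s$-regular path $f$ with $\|f(0)\|\leq1$ and $\|f(1)\|\geq b$.
\end{theorem}

\begin{theorem}\label{thm:rough}
If the cascade has holes, then there is a constant $\eta>0$ such that almost surely, for every $R\in\BN$,
\[
\liminf_{m\to\infty}\frac{\log L_m(R)}{m\log M}\geq1+\eta.
\]
\end{theorem}

These results lead to the following general form of our main theorem.

\begin{theorem}\label{thm:general}
Consider any cascade. If $s_*=\infty$, then $V$ is almost surely totally disconnected. Otherwise $s_*\leq d$ and, almost surely,
\begin{itemize}
\item[(i)] $V$ contains $s_*$-regular paths of arbitrarily large diameter;
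\item[(ii)] every non-trivial connected subset of $V$ has Hausdorff dimension at least $s_*$;
\item[(iii)] for all sufficiently large $R$ we have $L_m(R)=M^{s_*m+o(m)}$ as $m\to\infty$.
\end{itemize}
If the cascade has holes, then $s_*>1$.
\end{theorem}

\begin{proof}[Proof (using Theorems \ref{thm:criterion}, \ref{thm:paths} and \ref{thm:rough})]
Applying Lemma \ref{lem:lower}(b) along a sequence $t\uparrow s_*$ gives (ii). If $s_*=\infty$, it shows that $V$ has no non-trivial connected subset.

Suppose that $s_*<\infty$ and fix $b\geq2$. By Theorem \ref{thm:criterion} with $s=s_*$, we have $\BP(\CT_m(s_*))>\eps/2$ for every $m$. Hence
\begin{equation}\label{eq:positive}
\BP(\CT(s_*))\geq\eps/2.
\end{equation}
The event $\CT(s_*)$ depends only on the restriction of $(V_m)_{m\geq0}$ to $Q(b+1)$. By (C2) and (C3), its translates by the vectors of $(D+1)\BZ^d$ are independent and equally likely, so almost surely one of them occurs. Theorem \ref{thm:paths} then gives an $s_*$-regular path in $V$ whose endpoints are at distance at least $b-1$. This proves (i), and together with (ii) it shows that $s_*\leq d$.

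Let $f$ be such a path and let $Q(R)$ contain its image. For $\alpha<1/s_*$, sampling $f$ at $O(M^{m/\alpha})$ equally spaced times gives a chain in $V_m\cap Q(R)$ with mesh at most $M^{-m}$ and span at least $1$. This is the upper bound in (iii), and Lemma \ref{lem:lower}(a) gives the lower bound. The last assertion follows from (iii) and Theorem \ref{thm:rough}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Write $s_*(\lambda)$ for the exponent of the ball cascade and $\BP_\lambda$ for its law. In the usual monotone coupling the sets $V_m$ decrease with $\lambda$, so $s_*(\lambda)$ is non-decreasing. Fix $0<\lambda\leq\lambda_c$. For $\lambda'<\lambda$, non-trivial components exist with positive probability, so $s_*(\lambda')\leq d$ by Theorem \ref{thm:general}. Thus
\[
s:=\sup_{\lambda'<\lambda}s_*(\lambda')\leq\min\{d,s_*(\lambda)\}.
\]
Take $b=2$. Theorem \ref{thm:criterion} gives $\BP_{\lambda'}(\CT_m(s))>\eps/2$ for all $m$ and all $\lambda'<\lambda$, and neither $\eps$ nor the function $l$ depends on $\lambda'$. The event $\CT_m(s)$ is determined by the balls of radius larger than $2^{-m}$ that meet $Q(b+1)$. These form a Poisson process of finite total intensity, so $\BP_{\lambda'}(\CT_m(s))$ is continuous in $\lambda'$. Letting first $\lambda'\uparrow\lambda$ and then $m\to\infty$, we obtain $\BP_\lambda(\CT(s))\geq\eps/2$.

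By Theorem \ref{thm:paths}, with positive probability $\CV(\lambda\mu^E)$ has a non-trivial connected subset of dimension at most $s$. Lemma \ref{lem:lower}(b) now gives $s_*(\lambda)\leq s$. Hence $s_*(\lambda)=s\leq d$, which also proves left-continuity. The remaining claims follow from Theorem \ref{thm:general}.
\end{proof}

\begin{remark}\label{rem:annuli}
Consider the ball model with $\lambda\leq\lambda_c$. Let $E_k$ be the event that $\bigcap_{m\geq k}V_{k,m}$ contains an $s_*$-regular path from $Q(1)$ to $\partial Q(b)$. These events increase with $k$, and $\BP(E_0)>0$ by \eqref{eq:positive}. Their union is a tail event for the independent families of balls with radii in $(2^{-k-1},2^{-k}]$, $k\geq0$, so it has probability one. By scaling, the probability that $\CV(\lambda\mu^E)$ contains an $s_*$-regular path from $Q(2^k)$ to $\partial Q(2^kb)$ tends to one as $k\to\infty$.
\end{remark}

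\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

For $l\geq0$ and $z\in\BZ^d$, we call a chain $\gamma$ an \emph{$(l,z)$-crossing} if $M^l\gamma-z$ is a crossing. We first check that a long chain contains many of these.

\begin{lemma}\label{lem:row}
Let $n\geq1$, and let $\gamma$ be a chain starting at $x_0$, with mesh at most $M^{-l}$ and span at least $(n+b+1)M^{-l}$. Then there is a connected set $S\subset\BZ^d$ of $n$ sites, containing $\lfloor M^lx_0\rfloor$, such that for each $z\in S$ some subchain of $\gamma$ is an $(l,z)$-crossing.
\end{lemma}

\begin{proof}
By scaling we may take $l=0$. Write $\gamma=(x_0,\ldots,x_r)$ and $z_i=\lfloor x_i\rfloor$. Consecutive sites $z_i$ are equal or neighbours, and $\|z_r-z_0\|\geq n$. So the sequence $(z_i)$ visits at least $n$ distinct sites, and we let $S$ consist of the first $n$ of them. This set is connected and lies within distance $n$ of $z_0$. If $z_i\in S$, then $\|x_i-z_i\|\leq1$ and
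\[
\|x_r-z_i\|\geq\|x_r-x_0\|-1-n\geq b.
\]
Follow $\gamma$ from $x_i$ until it first reaches distance at least $b$ from $z_i$. As the mesh is at most $1$, this subchain stays in $z_i+Q(b+1)$, so it is a $(0,z_i)$-crossing.
\end{proof}

For the rest of this section, assume that $\BP(\CT_{m_0}(s))\leq\eps/2$. Since only finitely many $k$ are involved, we can choose $t>s$ such that
\begin{equation}\label{eq:t}
M^{t\,l(k)}\leq\lfloor M^{s\,l(k)}\rfloor+1\qquad\text{for all }0\leq k\leq m_0.
\end{equation}
We will show that $t$ is admissible. Put $m_1:=l(m_0)$ and $c:=M^{-tm_1}\leq1$.

For $l,h\geq0$, call a site $z$ \emph{$(l,h)$-cheap} if for some $m$ with $l\leq m\leq l+h$ there is an $(l,z)$-crossing $\gamma$ in $V_{l,m}$ with
\[
\cost_{t,m}(\gamma)<c\,M^{-tl}.
\]
We have $\cost_{t,m}(\gamma)=M^{-tl}\cost_{t,m-l}(M^l\gamma-z)$. By (C2), the probability that $z$ is $(l,h)$-cheap is therefore a number $\pi_h$ that does not depend on $l$ or $z$. Whether $z$ is $(l,h)$-cheap is determined by the restriction of $(M^lV_{l,m})_{m\geq l}$ to $z+Q(b+1)$. So by (C2) and (C3), for fixed $l$ and $h$ the cheap sites form a $D$-dependent process.

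\begin{lemma}\label{lem:induction}
We have $\pi_h\leq\eps$ for every $h\geq0$.
\end{lemma}

\begin{proof}
Looking at a single step shows that
\begin{equation}\label{eq:trivial}
\cost_{t,m}(\gamma)\geq c\qquad\text{if $m\leq m_1$ or if $\gamma$ has mesh larger than $M^{-m_1}$.}
\end{equation}
In particular $\pi_0=0$. Let $h\geq1$ and assume that $\pi_{h-1}\leq\eps$.

Put $n_k:=M^{j(k)}-b-1\geq1$. Let $F$ be the event that, for some $k\leq m_0$, there is a connected set of $n_k$ sites which meets $Q((b+1)M^{l(k)})$ and consists of $(l(k),h-1)$-cheap sites. Lemma \ref{lem:Peierls}, \eqref{eq:l} and \eqref{eq:A} give
\[
\BP(F)\leq\sum_{k=0}^{m_0}\big((2b+3)M^{l(k)}\big)^de^{-n_k}\leq\frac\eps2.
\]
It therefore suffices to show that the origin is not $(0,h)$-cheap when neither $F$ nor $\CT_{m_0}(s)$ occurs.

Assume that neither occurs. Let $m\leq h$ and let $\gamma$ be a crossing in $V_m$. We must show that $\cost_{t,m}(\gamma)\geq c$. By \eqref{eq:trivial}, we may suppose that $m>m_1$ and that $\gamma$ has mesh at most $M^{-m_1}$. Then $\gamma$ is a crossing in $V_{m_0}$ of mesh at most $M^{-m_0}$. Since $\CT_{m_0}(s)$ fails, there is $k\leq m_0$ with $N_k(\gamma)>M^{s\,l(k)}$. Write $l=l(k)$, so that $1\leq l\leq m_1$. As $N_k(\gamma)$ is an integer, \eqref{eq:t} gives
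\begin{equation}\label{eq:many}
N_k(\gamma)\geq M^{tl}.
\end{equation}

Let $\gamma'$ be one of the $N_k(\gamma)$ subchains between consecutive $k$-marks. It lies in $Q(b+1)$, has mesh at most $M^{-l}$, and has span at least $M^{-k}=(n_k+b+1)M^{-l}$. Apply Lemma \ref{lem:row} with $n=n_k$. Since $F$ fails, the resulting set contains a site $z$ that is not $(l,h-1)$-cheap. Some subchain $\gamma''$ of $\gamma'$ is an $(l,z)$-crossing. It lies in $V_m\subset V_{l,m}$, and $l\leq m\leq l+h-1$. Consequently
\[
\cost_{t,m}(\gamma')\geq\cost_{t,m}(\gamma'')\geq c\,M^{-tl}.
\]
Different subchains $\gamma'$ share no step. Summing over them and using \eqref{eq:many}, we get $\cost_{t,m}(\gamma)\geq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Call a site \emph{$l$-cheap} if it is $(l,h)$-cheap for some $h$. These events increase with $h$. By Lemma \ref{lem:induction}, the $l$-cheap sites therefore form a $D$-dependent process with marginals at most $\eps$.

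Fix $R\in\BN$. For large $l$, put $n=\lfloor M^l/R\rfloor-b-1\geq1$, and let $F_l$ be the event that some connected set of $n$ sites, all $l$-cheap, meets $Q(M^lR)$. By Lemma \ref{lem:Peierls}, $\BP(F_l)\leq(2M^lR+1)^de^{-n}$, which tends to $0$. So almost surely there is an $l$ for which $F_l$ fails.

Take such an $l$, any $m\geq0$, and any chain $\gamma$ in $V_m\cap Q(R)$ of span at least $1/R$. If $m<l$ or the mesh of $\gamma$ exceeds $M^{-l}$, then a single step costs at least $M^{-tl}$. Otherwise, by Lemma \ref{lem:row}, $\gamma$ contains an $(l,z)$-crossing for some $z$ that is not $l$-cheap. This crossing lies in $V_{l,m}$, so its cost is at least $cM^{-tl}$. In all cases $\cost_{t,m}(\gamma)\geq cM^{-tl}$, and hence $\kappa_t(R)>0$. Thus $t$ is admissible and $s_*\geq t>s$.
\end{proof}

\section{Proof of Theorem \ref{thm:paths}}\label{sec:paths}

This part is deterministic. Fix a realization in $\CT(s)$. For each $m$, choose a chain $\gamma_m$ as in the definition of $\CT_m(s)$. Define the decreasing sequence
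\[
w_k:=(k+1)^{-2}M^{-s\,l(k)},\qquad k\geq0.
\]
We parametrize $\gamma_m=(x_0,\ldots,x_n)$ by spending time $w_k$ at each $k$-mark. That is, we put
\[
T_i:=\sum_{k=0}^mw_k\,\big|\{\text{$k$-marks of $\gamma_m$ in }\{1,\ldots,i\}\}\big|,\qquad0\leq i\leq n.
\]
Then $T_0=0$ and $T_n\leq\sum_{k\geq0}(k+1)^{-2}<2$. For $u\in[-1,2]$, let $i(u):=0$ if $u<0$ and $i(u):=\max\{i:T_i\leq u\}$ otherwise. Set $g_m(u):=x_{i(u)}$. Note that $g_m(-1)=x_0$ and $g_m(2)=x_n$. We claim that for all $k\leq m$,
\begin{equation}\label{eq:modulus}
\|g_m(u)-g_m(v)\|\leq3M^{-k}\qquad\text{whenever }|u-v|<w_k.
\end{equation}
To see this, let $u<v$, write $i=i(u)$ and $i'=i(v)$, and assume that $i<i'$. Then $T_{i+1}>u$ and $T_{i'}\leq v$, so $T_{i'}-T_{i+1}<w_k$. Hence no $k$-mark lies in $\{i+2,\ldots,i'\}$. If $a$ is the last $k$-mark with $a\leq i+1$, then both $x_{i+1}$ and $x_{i'}$ are within distance $M^{-k}$ of $x_a$. Since also $\|x_{i+1}-x_i\|\leq M^{-m}\leq M^{-k}$, we obtain \eqref{eq:modulus}.

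The functions $g_m$ take values in $Q(b+1)$. Along a subsequence they converge at every rational point of $[-1,2]$. The limit $g$ satisfies \eqref{eq:modulus} for every $k$, so it extends to a continuous function on $[-1,2]$ with the same property. The sets $V_m$ are closed and decreasing, and $g_m$ takes values in $V_m$. Therefore $g$ takes values in $V$. Moreover $\|g(-1)\|\leq1$ and $\|g(2)\|\geq b$.

It remains to read off the modulus of continuity. Below, $C$ is a constant that may change from line to line. Let $0<h=|u-v|<w_0$, and choose $k$ with $w_{k+1}\leq h<w_k$. By \eqref{eq:l},
\[
M^{-sk}\leq C(k+2)^{s+2}\,w_{k+1}\leq C(k+2)^{s+2}\,h.
\]
Also $h<w_k\leq M^{-k}$, so $k+2\leq C\log(e/h)$. Using \eqref{eq:modulus} and $s\geq1$, we conclude that
\[
\|g(u)-g(v)\|\leq C\,h^{1/s}\log^{1+2/s}(e/h)\leq C\,h^{1/s}\log^3(e/h).
\]
As $g$ is bounded, $f(u):=g(3u-1)$ satisfies \eqref{eq:regular} on all of $[0,1]$. \qed

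\section{Proof of Theorem \ref{thm:rough}}\label{sec:rough}

In this section $|x|$ denotes the Euclidean norm of $x\in\BR^d$, and the \emph{length} of a chain is $\sum_i|x_i-x_{i-1}|$. Let $K$ be a large integer with $2dM^{-K}\leq1$, to be fixed below. For $j\geq0$ put
\[
U_j:=M^jV_{j+K-1,j+K}.
\]
Call $z\in\BZ^d$ \emph{$j$-straight} if $z+Q(2)$ contains a line segment whose endpoints are at distance at least $1/2$ and all of whose points are within distance $2dM^{-K}$ of $U_j$. This event depends only on $U_j\cap(z+Q(3))$. By (C2), $M^{K-1}(U_j-z)$ has the law of $V_1$. With (C3), it follows that the $j$-straight sites form a $(6+\rho)$-dependent process.

\begin{lemma}\label{lem:straight}
If the cascade has holes, then the probability that $z$ is $j$-straight tends to $0$ as $K\to\infty$, uniformly in $j$ and $z$.
\end{lemma}

\begin{proof}
After translation and scaling by $M^{K-1}$, the event says that $Q(2M^{K-1})$ contains a segment of diameter at least $M^{K-1}/2$, all of whose points are within distance $d$ of $V_1$. Round its endpoints to $\BZ^d$. This gives one of at most $(4M^{K-1}+1)^{2d}$ deterministic segments of diameter at least $M^{K-1}/2-1$, and its points are within distance $d+1$ of $V_1$.

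For large $K$, each of these deterministic segments has at least $\theta M^K$ sites $w\in\BZ^d$ within distance $1$ of it, at mutual distances larger than $2(d+2)+\rho$. Here $\theta>0$ depends only on $d$, $M$ and $\rho$. On our event all the corresponding cubes $w+Q(d+2)$ meet $V_1$. They do so independently, each with the same probability $q<1$. So the probability of the event is at most $(4M^{K-1}+1)^{2d}q^{\theta M^K}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Fix $K$ so that the probability in Lemma \ref{lem:straight} is at most $\eps(d,6+\rho)$, and fix $R\in\BN$. By Lemma \ref{lem:Peierls} and the Borel--Cantelli lemma, almost surely the following holds for all large $j$:
\begin{equation}\label{eq:animal}
\begin{array}{l}
\text{in every connected set $S\subset\BZ^d\cap Q(M^jR)$ with $|S|\geq M^j$,}\\
\text{at least half of the sites are not $j$-straight.}
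\end{array}
\end{equation}
Let $\Lambda_j\in[1,\infty]$ be the infimum of the lengths of chains in $V_j\cap Q(R)$ with mesh at most $M^{-j}$ and span at least $1$. This sequence is non-decreasing, and $L_j(R)\geq M^j\Lambda_j/\sqrt d$. Put $\tau:=M^{-2K}$. It suffices to prove that, when \eqref{eq:animal} holds and $M^j\geq8$,
\begin{equation}\label{eq:gain}
\Lambda_{j+K}\geq\Big(1+\frac{\tau}{8\sqrt d}\Big)\Lambda_j.
\end{equation}

Take a chain as in the definition of $\Lambda_{j+K}$ and multiply it by $M^j$. The resulting chain $\gamma$ lies in $M^jV_{j+K}\subset U_j$, and has mesh at most $M^{-K}\leq1/2$ and span at least $M^j$. Let $y_0$ be its first point. Given $y_a$, let $y_{a+1}$ be the point of $\gamma$ just before the next exit from $y_a+Q(1)$. If there is no such exit, let $y_{a+1}$ be the last point of $\gamma$ and stop. This produces a chain $(y_0,\ldots,y_r)$ of mesh at most $1$, and all its steps except possibly the last cover a distance of at least $1/2$. It lies in $M^j(V_j\cap Q(R))$ and has the same endpoints as $\gamma$. Hence its length is at least $M^j\Lambda_j$.

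The set $S:=\{\lfloor y_a\rfloor:0\leq a\leq r\}$ is connected, lies in $Q(M^jR)$, and has at least $M^j$ sites. We can shorten $(y_a)$ by jumping, on entering a cell $z+[0,1)^d$, to the last of its points in that cell. The shortened chain has the same endpoints, mesh at most $1$, and at most two points per cell. Therefore
\begin{equation}\label{eq:S}
M^j\Lambda_j\leq2\sqrt d\,|S|.
\end{equation}

Suppose that $a\leq r-2$ and that the part of $\gamma$ from $y_a$ to $y_{a+1}$ has length at most $\sigma+\tau$, where $\sigma:=|y_{a+1}-y_a|\leq\sqrt d$. The polygon through its points then lies in the ellipsoid of revolution with foci $y_a$ and $y_{a+1}$ and semi-minor axis
\[
\tfrac12\sqrt{2\sigma\tau+\tau^2}\leq dM^{-K}.
\]
The orthogonal projection of this polygon onto the line through the foci covers the segment $[y_a,y_{a+1}]$. So each point of the segment is within distance $dM^{-K}$ of the polygon, and thus within distance $2dM^{-K}$ of a point of $\gamma$. This means that $\lfloor y_a\rfloor$ is $j$-straight.

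By \eqref{eq:animal}, there are thus at least $|S|/2-2\geq|S|/4$ indices $a$ for which the part of $\gamma$ from $y_a$ to $y_{a+1}$ is longer than $|y_{a+1}-y_a|+\tau$. Using \eqref{eq:S}, we see that the length of $\gamma$ is at least
\[
M^j\Lambda_j+\frac{\tau|S|}4\geq\Big(1+\frac\tau{8\sqrt d}\Big)M^j\Lambda_j.
\]
This proves \eqref{eq:gain}, and the theorem follows with $\eta=\log\big(1+\tau/(8\sqrt d)\big)/(K\log M)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:Mandelbrot} and Corollary \ref{cor:cells}}\label{sec:applications}

Both proofs use the following observation. If a non-constant path meets an open set, then it has a non-constant subpath inside that set. Indeed, take a time at which the path is in the set, and slightly enlarge the maximal interval around this time on which the path is constant. Moreover, a non-constant subpath of an $s$-regular path is $s$-regular after an affine change of time.

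\begin{proof}[Proof of Theorem \ref{thm:Mandelbrot}]
Let $s_*$ be the exponent of the cascade attached to fractal percolation. If $p>p_c$, then $\CD\subset V$ has a non-trivial component with positive probability, so $s_*\leq d$ by Theorem \ref{thm:general}. The probability of $\CT_m(d)$ is a polynomial in $p$, and by Theorem \ref{thm:criterion} it exceeds $\eps/2$ for all $p>p_c$. So $\BP(\CT(d))\geq\eps/2$ at $p=p_c$ as well. By Theorems \ref{thm:paths} and \ref{thm:general}, we conclude that $1<s_*\leq d$ for all $p\in[p_c,1)$, and that (ii) holds.

Almost surely $V$ contains an $s_*$-regular path. Its image is covered by finitely many of the closed copies of $\CD$ that make up $V$. If the path is not contained in the first of them, then by the observation above it has a non-constant subpath that avoids this copy. Repeating this, we reach a non-constant subpath inside a single copy. Hence the probability $q$ that $\CD$ contains no $s_*$-regular path satisfies $q<1$.

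If $\CD$ contains no such path, then neither does any of the rescaled copies of $\CD$ in the retained cubes of the first generation. Therefore $q\leq(1-p+pq)^{M^d}$. The right-hand side is the offspring generating function of the branching process of surviving cubes, evaluated at $q$. By strict convexity and $q<1$, it follows that $q\leq\BP(\CD=\emptyset)$. The reverse inequality is trivial, and (i) follows.

For (iii), let $f$ be an $s_*$-regular path in $\CD$, and let $\delta$ be at most the diameter of its image. The surviving cubes of generation $m$ that meet this image have a connected union of diameter at least $\delta$. By \eqref{eq:regular} there are at most $M^{s_*m+o(m)}$ of them. Conversely, take $n$ surviving cubes of generation $m$ whose union is connected and has diameter at least $\delta$. Joining two points of the union at maximal distance through centres of these cubes, we get a chain in $V_m\cap Q(1)$ with mesh at most $M^{-m}$, span at least $\delta$, and at most $n+1$ steps. Lemma \ref{lem:lower}(a) then gives the lower bound.
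\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cells}]
The centres and radii of the hemispheres of radius at most $1$ form the process $\Psi(\lambda\mu^E)$.

Let $\lambda>\lambda_c$. A cell containing a point of height at least $2^{-k}$ lies outside all hemispheres of radius at most $2^{-k}$. So the part of its ideal boundary in $\BR^d$ avoids all the corresponding open balls. The complement of these balls has the law of $2^{-k}\CV(\lambda\mu^E)$, and almost surely it is totally disconnected for every $k$. The ideal boundary is a compact subset of $\BR^d\cup\{\infty\}$, and a non-trivial continuum always has a non-trivial subcontinuum avoiding a given point. Hence the ideal boundary is totally disconnected.

Let $\lambda\leq\lambda_c$. By Theorem \ref{thm:ball}, there is an $s_*$-regular path $f$ in $\CV(\lambda\mu^E)\cap Q(R)$ for some $R\in\BN$. No hemisphere of radius at most $1$ meets $f([0,1])\times(0,1)$. The expected number of larger hemispheres that meet $Q(R)\times(0,1)$ is at most a constant times $\int_1^\infty r^{d-1}r^{-(d+1)}\mathrm dr<\infty$, so there are only finitely many. Passing to a non-constant subpath finitely many times, we may assume that for each of them the image of $f$ is either contained in the corresponding open ball or disjoint from it. By compactness, $f([0,1])\times(0,h)$ misses these hemispheres too when $h>0$ is small enough. This set is connected, so it lies in one cell.
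\end{proof}

\end{document}
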